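# Minimal surfaces asymptotic to two intersecting planes are Scherk surfaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In [7], Meeks and Wolf studied connected, properly immersed minimal surfaces of $\mathbb R^3$ whose area growth is less than that of three planes. Assuming an infinite symmetry group, they proved that such a surface is a plane, a catenoid or a singly periodic Scherk surface. The Scherk uniqueness conjecture [6, 7] says that the symmetry assumption can be removed.

Up to similarity, the singly periodic Scherk surfaces are
$$\cos^2a\,\cosh\frac{x}{\cos a}-\sin^2a\,\cosh\frac{y}{\sin a}=\cos z,\qquad 0<a<\frac\pi2 .$$
Each looks like two planes whose line of intersection has been replaced by a row of handles. They are the local model in the gluing constructions of Traizet [12] and Kapouleas [3]. The conjecture predicts in particular that two intersecting planes have no other minimal desingularization.

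The earlier characterizations, such as [7] and the genus zero classification of Pérez and Traizet [8], start from a periodic surface. Without a period, there are infinitely many handles of unknown sizes and positions.

In this paper we solve the desingularization problem. *A connected, properly immersed minimal surface which has a pair of intersecting planes as one of its tangent cones at infinity is a singly periodic Scherk surface* (Theorem 4.1). Nothing is assumed about symmetry, topology, curvature or uniqueness of the cone. We do not treat the remaining case of the conjecture, where every tangent cone is a double plane and the expected answer is the catenoid.

Our limiting arguments resemble those of Mazet, Rodríguez and Rosenberg [5]. Lacking a maximum principle at infinity, they take limits of sequences which can degenerate only along divergence lines, and use flux to decide whether these lines occur. Here the sequences are translates and dilates of one surface, and a divergence line is a line along which the handles collapse.

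In Section 3 we treat surfaces at bounded distance from two planes. Alexandrov reflection, used as in [10, 7], gives two planes of symmetry. The main step, in Section 3.3, is a maximum principle for a weighted curvature of the symmetry curves. It replaces the deformation argument of [7], and it compares the surface with Scherk's at points with the same normal, in the spirit of [9]. In Section 4 we reduce the general case to this one by an improvement of flatness, whose outline follows Simon [11].

## 2. Preliminaries

We write $X=(x,y,z)$, $X'=(x,y,0)$, $\rho=|X'|$ and $B_R=B(0,R)$. The unit normal of a surface is $N=(N_1,N_2,N_3)$. Let $\mathcal M$ be the set of properly embedded minimal surfaces $M$ without boundary such that
$$\operatorname{Area}(M\cap B(p,r))\le 2\pi r^2\quad\text{for all }p,r .$$

A *cross* is the union of two distinct intersecting planes, each with multiplicity one. Their intersection is its *axis*. In adapted coordinates a cross is
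$$\mathcal C_a=\{s|x|=c|y|\},\qquad c=\cos a,\quad s=\sin a,$$
and we call $a$ its angle. The constants $C,K$ below are uniform for $a$ in a compact subset of $(0,\pi/2)$.

We use the monotonicity formula and Allard's compactness and regularity theorems [1]. In particular, when minimal surfaces converge as varifolds, their supports converge locally in the Hausdorff sense, and the convergence is smooth near points where the limit has density one. We also use two further results.

- A stationary integral $1$-varifold in $\mathbb S^2$ is a finite geodesic net with integer multiplicities [2].
- A limit of stationary integral varifolds with zero boundary mod $2$ has zero boundary mod $2$ [13].

**Lemma 2.1.** *A stationary integral $2$-cone in $\mathbb R^3$ with zero boundary mod $2$ and density less than $3$ is a plane, a double plane or a cross.*

*Proof.* The density is largest at the vertex of the cone. So the number of arcs at a vertex of the link, counted with multiplicity, is even and less than $6$. Two or four coplanar unit vectors with zero sum are opposite in pairs. Hence the link is a sum of great circles, and there are at most two. ∎

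**Theorem 2.2 (Compactness theorem).** *Every sequence in $\mathcal M$ has a subsequence converging to a cross, to a double plane, or smoothly with multiplicity one to a possibly empty element of $\mathcal M$. A disconnected element of $\mathcal M$ is a pair of parallel planes.*

*Proof.* If a varifold limit has a point of density $2$, it is a cone by monotonicity, and Lemma 2.1 applies. Otherwise Lemma 2.1 shows that all its tangent cones are planes of multiplicity one, and Allard's theorem applies. Finally, each component of an element of $\mathcal M$ has density at least $1$ at infinity, with equality only for a plane. ∎

When the limit is a cross, the convergence is smooth off the axis, which we call the *divergence line* of the subsequence.

We say that $M$ is *$d$-close* to a cross $\mathcal C$ in a set $B$ if every point of $M\cap B$ is within distance $d$ of $\mathcal C$, and every point of $\mathcal C\cap B$ is within distance $d$ of $M$. Put
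$$\nu_1=-\nu_3=(c,s,0),\qquad \nu_2=-\nu_4=(-c,s,0),\qquad n_i=e_3\times\nu_i .$$

**Lemma 2.3 (Wing lemma).** *Let $M\in\mathcal M$ be $1$-close to $\mathcal C_a$ in $B_{100R}$, where $R\le\infty$ is large. In the region $\{\rho,|z|\le10R\}$, $M$ consists of a core contained in $\{\rho\le K+1\}$ and four wings*
$$\{t\nu_i+u_i(t,z)n_i+ze_3:\ t>K\},$$
*where*
$$|u_i|\le1,\qquad |\nabla u_i|\le Ct^{-1},\qquad |\nabla^2u_i|\le Ct^{-2},\qquad |\Delta u_i|\le Ct^{-4}.$$

*Proof.* Rescale $B(ze_3,3t)$ by $1/t$. Along any sequence with $t\to\infty$, the support of the limit in $B_3$ is a cross. By Theorem 2.2 the convergence is smooth, with multiplicity one, off the axis. This gives graphs of small gradient for $t>K$. The bounds follow from interior estimates and the minimal surface equation. ∎

For $2\le r\le 6R$ and $|z_0|\le2R$, the lemma and the area bound give
$$|N_3|\le\frac{C}{1+\rho},\qquad |X'\cdot N|\le C,\qquad \int_{M\cap\{\rho\le r,\ |z-z_0|\le r\}}\frac1{1+\rho}\le Cr\log r. \tag{1}$$

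Extend $u_i$ by $0$ for $0<t\le K$. Fix a smooth radial probability density $\eta$ on $\mathbb R^2$ and a smooth probability density $\omega$ on $\mathbb R$. We take both supported in the unit ball and equal to a positive constant near $0$. With $\eta_r=r^{-2}\eta(\cdot/r)$ and $\omega_r=r^{-1}\omega(\cdot/r)$, define
$$m_j(z_0,r)=\iint_{t>0}(u_j-u_{j+2})\,\eta_r(t,z-z_0)\,dt\,dz\qquad(j=1,2),$$
$$\tau(z_0,r)=\int_{M\cap\{\rho<r\}}\omega_r(z-z_0)\,N_3^2 .$$
Thus $m_j$ is the mean height of $M$ over the $j$-th plane, and $\tau$ measures the size of the handles.

**Lemma 2.4 (Flux lemma).** *In the situation of Lemma 2.3, let $2\le r\le r'\le R$ and $|z_0|\le2R$.*

*(i) $|m_j(z_0,r)-m_j(z_0,r')|\le Cr^{-1/2}$.*

*(ii) $|\tau(z_0,r)-\tau(0,r)|\le Cr^{-1/2}$.*

*(iii) If $R=\infty$ and $\psi\in C_c^\infty(\mathbb R^2)$ is even in $t$, then*
$$\Big|\iint_{t>0}\sum_{i=1}^4u_i(rt,z_0+rz)\,\Delta(t\psi)\,dt\,dz\Big|\le \frac{C_\psi}r .$$

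*Proof.* We use that $\int_M\operatorname{div}_MY=0$ for every compactly supported field $Y$.

(i) Put $Z=X-z_0e_3$ and $\sigma=|Z|$, and suppose first that $r'\le2r$. Since $\eta_r-\eta_{r'}$ has mean zero, there is a smooth compactly supported radial function $\Phi(\sigma)$ with $\Phi''+\Phi'/\sigma=\eta_r-\eta_{r'}$. On $M$,
$$\Delta_M\Phi=\eta_r(\sigma)-\eta_{r'}(\sigma)-\sigma^{-2}(\Phi''-\Phi'/\sigma)(Z\cdot N)^2 .$$
The coefficient of $(Z\cdot N)^2$ is $O(r^{-4})$, and $|Z\cdot N|\le Cr/(1+\rho)$ on its support. As $X'$ is harmonic on $M$, (1) gives
$$\Big|\int_MX'\,(\eta_r-\eta_{r'})(\sigma)\Big|\le C\,\frac{\log r}r .$$
On a wing, $X'=t\nu_i+u_in_i$, the area element is $1+O(t^{-2})$, and $\eta_r(\sigma)=\eta_r(t,z-z_0)+O(r^{-4})$. The terms $t\nu_i$ cancel, and the core contributes $O(1/r)$. Hence
$$\int_MX'\eta_r(\sigma)=m_1(z_0,r)\,n_1+m_2(z_0,r)\,n_2+O\Big(\frac{\log r}r\Big).$$
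Summing over dyadic scales proves (i).

(ii) Let $g=\omega_r(\cdot-z_0)-\omega_{r'}(\cdot-z_1)$, with $r\le r'\le2r$ and $|z_0-z_1|\le2r$. Let $G$ be its compactly supported primitive. Take a cutoff $\chi(\rho)$ at scale $r$, equal to $1$ for $\rho\le r$ and to $0$ for $\rho\ge2r$, and set
$$Y=g(z)\chi X'-G(z)(\rho\chi)'e_3 .$$
Its cylindrical components satisfy $\partial_\rho Y_\rho+\partial_zY_3=0$. Therefore $\operatorname{div}_MY$ is a quadratic form in $(X'\cdot N)/\rho$ and $N_3$, with coefficients $O(1/r)$. It is $O(r^{-3})$ for $\rho\ge r$, while for $\rho<r$
$$\operatorname{div}_MY=2gN_3^2-g'\,(X'\cdot N)N_3 .$$
Using (1), we get $|\tau(z_0,r)-\tau(z_1,r')|\le Cr^{-1}\log r$. We apply this along a dyadic chain from $(z_0,r)$ to $(z_0,R)$, then to $(0,R)$, and down to $(0,r)$. If $R=\infty$, any large finite value will do.

(iii) Take $Y=\Psi(\rho,z)\,e_3\times X$, where $\Psi(\rho,z)=\psi(\rho/r,(z-z_0)/r)$. Then $\operatorname{div}_MY=-(N\cdot\nabla\Psi)\,(N\cdot(e_3\times X))$, and the core contributes $O(1)$. On a wing, with $\Psi$ evaluated at $(t,z)$,
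$$\operatorname{div}_MY\,dA=\big[\Psi_t\,(t\partial_tu_i-u_i)+t\Psi_z\,\partial_zu_i+O(r^{-1}t^{-2})\big]\,dt\,dz .$$
Integration by parts gives $\sum_i\iint u_i\,\Delta(t\Psi)=O(1)$, which is (iii) after rescaling. ∎

## 3. A particular case: surfaces at bounded distance from a cross

**Theorem 3.1.** *If $M\in\mathcal M$ is $d$-close to a cross in all of $\mathbb R^3$ for some $d$, then $M$ is a singly periodic Scherk surface.*

Such an $M$ is connected by Theorem 2.2. We may assume it is $1$-close to $\mathcal C_a$. By Lemma 2.4(i), $m_j(z,r)$ converges as $r\to\infty$. The limit does not depend on $z$, because $|m_j(z,r)-m_j(0,r)|\le C|z|/r$. A horizontal translation by $b$ adds $b\cdot n_j$ to this limit. So, after a translation and a dilation, $M$ is $1$-close to $\mathcal C_a$ and
$$|m_j(z,r)|\le Cr^{-1/2}\qquad(z\in\mathbb R,\ r\ge2).$$
We then say that $M$ is *centered*, and we assume this throughout the section. By Theorem 2.2, any sequence of vertical translates of $M$ has a subsequence converging either to $\mathcal C_a$ or smoothly to a centered surface.

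### 3.1. Planes of symmetry

**Lemma 3.2.** *The sums $u_i+u_{i+1}$ (indices mod $4$) tend to $0$ as $t\to\infty$, uniformly in $z$.*

*Proof.* Let $r_k\to\infty$ and $z_k\in\mathbb R$. Along a subsequence, $u_i(r_kt,z_k+r_kz)$ converges to a bounded harmonic function $v_i$ on $\{t>0\}$. Since $M$ is centered, all $\eta$-averages of $v_j-v_{j+2}$ about boundary points vanish. Its nontangential limits are thus zero almost everywhere, so $v_j=v_{j+2}$. By Lemma 2.4(iii), the odd extension of $\sum v_i$ is harmonic on $\mathbb R^2$. It is bounded, hence zero. So $v_i+v_{i+1}=0$. ∎

**Proposition 3.3.** *$M$ is symmetric in the planes $\{x=0\}$ and $\{y=0\}$. For a suitable orientation, $N_1>0$ where $x>0$, and $N_2<0$ where $y>0$.*

*Proof.* Recall how two minimal surfaces through a point $p$ meet, if they do not coincide near $p$. Their intersection consists of arcs issuing from $p$, along which they are transverse except possibly at $p$. If they are tangent at $p$, there are at least four arcs.

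Call *chord* a pair of distinct points of $M$ on a line parallel to $e_1$, and call the mean of their $x$-coordinates its *center*. For $|y|$ large, a chord joins two adjacent wings. By Lemma 3.2 and the gradient bound on the $u_i$, its center tends to $0$ as $|y|\to\infty$, uniformly in $z$. So the supremum $\mu$ of all centers is finite.

Suppose $\mu>0$, and take chords whose centers tend to $\mu$. They stay at bounded distance from the axis. After vertical translations, a subsequence converges to points $p,p'$ of a limit $M_\infty$. These points are mirror images in $P=\{x=\mu\}$. If $p=p'$, the convergence is smooth near $p$, and $e_1$ is tangent to $M_\infty$ there. Neither $p\ne p'$ nor $p=p'$ is possible on $\mathcal C_a$, so $M_\infty$ is a centered surface.

Let $M_\infty^*$ be its mirror image in $P$. A transverse intersection of $M_\infty$ and $M_\infty^*$ off $P$ would persist under perturbation of the surface and of the plane. It would give a chord of $M$ with center larger than $\mu$. If $p\neq p'$, the two surfaces therefore coincide near $p$. If $p=p'$, they are tangent at $p$ and only two arcs of their intersection can lie in $P$, so again they coincide. By analyticity $M_\infty^*=M_\infty$, which contradicts Lemma 3.2 for $M_\infty$.

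Thus $\mu\le0$. Arguing from the other side, we find that every chord has center $0$. The wings are then symmetric in $\{x=0\}$, and by analyticity so is $M$. If $N_1(p)=0$ with $x(p)\ne0$, reflection in $\{x=x(p)\}$ produces, as above, a chord of center $x(p)$. Hence $N_1\ne0$ where $x\ne0$. The same reasoning applies to $y$.

The two sectors of $\mathbb R^3\setminus M$ around the positive $x$-axis and the positive $y$-axis are separated by one wing. So they lie in different components of $\mathbb R^3\setminus M$. Let $N$ point into the first component. A ray with direction $e_1$ from a point of $M\cap\{x>0\}$ does not meet $M$ again, so $N_1>0$ there. Likewise $N_2<0$ on $M\cap\{y>0\}$. ∎

### 3.2. The conformal structure of a quarter

Let $\Sigma=M\cap\{x>0,\ y>0\}$. Being embedded and not flat, $M$ meets its planes of symmetry orthogonally. So $\partial\Sigma$ consists of open *edges*, lying in $\{x=0\}$ or $\{y=0\}$, and of isolated *vertices* on the $z$-axis, where $N=\pm e_3$. It lies at bounded distance from the axis.

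**Lemma 3.4.** *The height $z$ has a harmonic conjugate $h$ on $\Sigma$ such that $w=z+ih$ is a homeomorphism from $\overline\Sigma$ onto $\{h\ge0\}$. Moreover $x_h,y_h>0$ for $h>0$.*

*Proof.* The field $J=e_3\times N=(-N_2,N_1,0)$ is horizontal and tangent to $M$. It is $\nabla^Mz$ rotated by a right angle, so it is locally the gradient of a conjugate of $z$. In $\Sigma$, both $x$ and $y$ increase strictly along $J$. Hence each integral curve in $\Sigma$ starts at a point of $\partial\Sigma$ and escapes along the first wing. This wing has one horizontal curve at each height, so each horizontal section of $\Sigma$ is a single arc. The flow pushes any loop into the wing, so $\Sigma$ is simply connected.

Every point of $\partial\Sigma$ is the initial point of such an arc. On an edge, $J$ is nonzero, normal to the edge, and points into $\Sigma$. At a vertex, $M$ is the graph of a function that is even in $x$ and $y$. Its first nonconstant Taylor term is a multiple of $\operatorname{Re}(x+iy)^{2j}$, so a level curve enters the open quadrant.

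Thus $z:\partial\Sigma\to\mathbb R$ is a continuous bijection of $1$-manifolds, and $\partial\Sigma$ is connected. The primitive $h$ of $J$ is therefore constant on $\partial\Sigma$, and we take this constant to be $0$. Along each section, $h$ increases to $+\infty$. So $w$ is a continuous proper bijection onto $\{h\ge0\}$. ∎

We now work on the half-plane. For a harmonic function $f$, write $Df=f_h+if_z$, which is holomorphic. Conformality reads $(Dx)^2+(Dy)^2=1$. Since $x_h,y_h>0$, there is a holomorphic function $\varphi=\alpha+i\beta$ with $0<\alpha<\pi/2$ and
$$Dx=\cos\varphi,\qquad Dy=\sin\varphi .$$
The normal and the principal curvature $\kappa\ge0$ are
$$N=\frac{(\sin\alpha,\,-\cos\alpha,\,\sinh\beta)}{\cosh\beta},\qquad \kappa=\frac{|\varphi'|}{\cosh^2\beta}. \tag{2}$$
The function $\varphi$ is analytic across the edges, and $|\beta|\to\infty$ at the vertices. The Hopf lemma and the equation $\beta_z=-\alpha_h$ give
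$$\begin{aligned}
&\alpha=0,&&\beta_z<0,&&y_z=\sinh\beta&&\text{on the edges in }\{x=0\},\\
&\alpha=\pi/2,&&\beta_z>0,&&x_z=-\sinh\beta&&\text{on the edges in }\{y=0\}.
\end{aligned}\tag{3}$$

**Lemma 3.5.** *We have*
$$|\varphi-a|\le C/h,\qquad\text{and}\qquad \cosh\beta\le Ch^{-1/2}\ \text{ for }h\le1. \tag{4}$$
*Every edge is a bounded interval. The functions $f_1=x-ch$ and $f_2=y-sh$ are bounded, nonnegative and uniformly continuous on $\{h\ge0\}$.*

*Proof.* The harmonic function $cy-sx$ is bounded by $1$, and $D(cy-sx)=\sin(\varphi-a)$. The gradient estimate gives the first bound. The Schwarz–Pick lemma for the strip gives $|\varphi'|\le1/(2h)$, and integrating from $h=1$ gives the second.

If an edge were unbounded, the bounded harmonic function $\alpha$ would tend to $0$ or $\pi/2$ in that direction on every line $h=\text{const}$. This contradicts (4).

For $h\ge1$ we have $D(cf_1+sf_2)=\cos(\varphi-a)-1=O(h^{-2})$. So $cf_1+sf_2$ differs from a constant by $O(1/h)$. Since $cf_2-sf_1=cy-sx$, both $f_j$ are bounded for $h\ge1$. For $h\le1$ we have $|\nabla f_j|\le Ch^{-1/2}$, which gives boundedness and uniform continuity. The boundary values are nonnegative, so $f_j\ge0$. ∎

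The next lemma is a Harnack inequality that is uniform along the whole axis.

**Lemma 3.6.** *Let $U_1,U_2\ge0$ be harmonic on $\{h>0\}$, with $DU_j=F\,Df_j$ for one meromorphic function $F$. Put $T=cU_1+sU_2$. Then either $T\equiv0$ or $\inf_{z\in\mathbb R}T(z+i)>0$.*

*Proof.* We have
$$DT=F\,(\cos(\varphi-a)-1)=-\tan\frac{\varphi-a}2\;D(cU_2-sU_1).$$
A nonnegative harmonic function on the half-plane satisfies $|\nabla U_j|\le U_j/h$. If $T\not\equiv0$, (4) then gives $|\nabla\log T|\le Ch^{-2}$ for $h\ge1$. So $\log T(z+ih)$ has a finite limit as $h\to\infty$, independent of $z$, and $\log T(z+i)$ is within $C$ of this limit. ∎

**Proposition 3.7.** *No sequence of vertical translates of $M$ has a divergence line. In particular, $\kappa$ is bounded on $\partial\Sigma$.*

*Proof.* Suppose $M-z_ke_3\to\mathcal C_a$. By Lemma 3.5, a subsequence of $f_j(\cdot+z_k)$ converges locally uniformly on $\{h\ge0\}$ to a bounded harmonic function. On $\{h=0\}$ we have $xy=0$, and in the limit also $sx=cy$. So both limits have zero boundary values and vanish identically. This contradicts Lemma 3.6 with $U_j=f_j$, because $cf_1+sf_2$ is positive on the edges. ∎

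### 3.3. A maximum principle

Define
$$\xi_1=\operatorname{Re}\int_0^{\varphi}\frac{d\zeta}{\cos\zeta+c},\qquad \xi_2=\operatorname{Re}\int_{\varphi}^{\pi/2}\frac{d\zeta}{\sin\zeta+s},\qquad q=\frac{i\varphi'}{\cos^2\varphi-c^2}.$$
The two integrands are holomorphic on the closed strip $0\le\operatorname{Re}\zeta\le\pi/2$. We have $\xi_1=0$ when $\alpha=0$, and $\xi_2=0$ when $\alpha=\pi/2$. Integrating across the strip gives $|\xi_j|\le Ce^{-|\beta|}$. So the $\xi_j$ are bounded harmonic functions of $w$, continuous on $\{h\ge0\}$ and zero at the vertices. Since $\cos^2\varphi-c^2=s^2-\sin^2\varphi$,
$$D\xi_1=q\,(\cos\varphi-c)=q\,Df_1,\qquad D\xi_2=q\,(\sin\varphi-s)=q\,Df_2. \tag{5}$$

By (2) and (3), the meromorphic function $q$ is real and positive on the edges, where
$$q=\frac{\kappa}{1-s^2N_1^2-c^2N_2^2}. \tag{6}$$
Near a vertex, $|q|=\kappa\cosh^2\beta/|\cos^2\varphi-c^2|$ is bounded. By reflection, $q$ is therefore holomorphic near the whole real axis, and (6) holds at the vertices too. By Proposition 3.7,
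$$Q=\sup_{\mathbb R}q\in(0,\infty).$$

**Claim 3.8.** *The functions $U_j=Qf_j-\xi_j$ are nonnegative.*

*Proof.* They are bounded and harmonic, so it is enough to examine their boundary values. The function $U_1$ vanishes at the vertices and on the edges in $\{x=0\}$. On an edge in $\{y=0\}$, (3) and (5) give
$$\partial_zU_1=-(Q-q)\sinh\beta,$$
with $\beta$ increasing. So along this edge $U_1$ is first nondecreasing and then nonincreasing. It vanishes at both endpoints, hence it is nonnegative. The argument for $U_2$ is the same, with the two kinds of edge exchanged. ∎

*Proof of Theorem 3.1.* We show that $q\equiv Q$.

**⋆ First case: $q(z_0)=Q$ for some $z_0\in\mathbb R$.** One of $x,y$ vanishes at $z_0$, say $x$. Then $U_1(z_0)=0$. By (4) and (5), for small $h$,
$$|DU_1(z_0+ih)|=|Q-q|\,|\cos\varphi-c|=O(h^{1/2}).$$
Hence $U_1(z_0+ih)=O(h^{3/2})$. But Harnack's inequality gives $U_1(z_0+ih)\ge h\,U_1(z_0+i)$ for $h\le1$. So $U_1\equiv0$. By (5), $q\equiv Q$, and then $U_2\equiv0$ as well.

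**⋆ Second case: the supremum is not attained.** Choose $z_k$ with $q(z_k)\to Q$. By Proposition 3.7, a subsequence of $M-z_ke_3$ converges smoothly to a centered surface $M_\infty$. By (6), the function $q$ of $M_\infty$ is at most $Q$ on $\mathbb R$ and equals $Q$ at $0$. By the first case, the functions $U_j$ of $M_\infty$ vanish.

The conformal parametrizations converge, since $h$ is the primitive of $e_3\times N$ that vanishes on $\partial\Sigma$. Hence $U_j(z_k+i)\to0$. Lemma 3.6 with $F=Q-q$ now gives $U_1\equiv U_2\equiv0$ for $M$ itself. So $q\equiv Q$, and this case does not occur.

Put $G=e^{i\varphi}$. The identity $q\equiv Q$ becomes
$$dw=\frac4Q\,\frac{G\,dG}{G^4-2\cos(2a)\,G^2+1},$$
and the definition of $\varphi$ gives
$$(y,-x,z)=\operatorname{Re}\int\Big(\frac{G^{-1}-G}2,\ \frac{i(G^{-1}+G)}2,\ 1\Big)\,dw .$$
These are the Weierstrass data of the singly periodic Scherk surface with ends at $G=\pm e^{\pm ia}$ (see [4]). By analyticity, $M$ is this surface. ∎

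## 4. A general uniqueness theorem

**Theorem 4.1.** *Let $M$ be a connected, properly immersed minimal surface without boundary in $\mathbb R^3$. Suppose that, for some sequence $R_k\to\infty$, the surfaces $M/R_k$ converge as varifolds to a cross. Then $M$ is a singly periodic Scherk surface.*

By monotonicity, all area ratios of $M$ are at most $2$. At a double point, $M$ would be a cone, hence flat by analyticity and connectedness. So $M$ is embedded, and $M\in\mathcal M$. It remains to prove that $M$ is at bounded distance from a cross.

Fix a compact interval $I\subset(0,\pi/2)$ whose interior contains the angle of the given cross. A triple $(\mathcal C,d,R)$ is *admissible* if:

- $\mathcal C$ is a cross with angle in $I$;
- its axis meets $B_{R/2}$;
- $M$ is $d$-close to $\mathcal C$ in $B_R$.

**Lemma 4.2.** *There is $C_M$ such that, for every admissible triple with $d\ge1$, the axis passes within distance $C_Md$ of the origin.*

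*Proof.* Otherwise there are admissible triples whose axes are at distances $\ell_k$ from the origin, with $\ell_k/d_k\to\infty$. A subsequence of $M/\ell_k$ converges to a cone with vertex $0$. In $B_2$ its support is a cross whose axis misses $0$, which is impossible. ∎

**Proposition 4.3.** *There are $\theta\in(0,1)$, $\delta>0$, $d_0\ge1$ and $C_1$ with the following property. If $(\mathcal C,d,R)$ is admissible and $d_0\le d\le\delta R$, then there is an admissible triple $(\mathcal C',\theta d/2,\theta R)$ such that the unit normals of $\mathcal C'$ differ from those of $\mathcal C$ by at most $C_1d/R$.*

*Proof.* The constants $\theta$ and $C_1$ will be absolute. It suffices to take admissible triples $(\mathcal C_k,d_k,R_k)$ with $d_k\to\infty$ and $d_k/R_k\to0$, and to obtain the conclusion along a subsequence.

Move the origin to the nearest point of the axis, use adapted coordinates, and dilate by $1/d_k$. We get surfaces $M_k\in\mathcal M$ which are $1$-close to $\mathcal C_{a_k}$ in $B_{100L_k}$, where
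$$L_k=\frac{R_k}{200\,d_k}\to\infty .$$
We may assume $a_k\to a$. A superscript $k$ marks the quantities of Section 2 associated with $M_k$.

**Claim 4.4.** *If $|z_k|\le2L_k$, then every subsequential limit of $M_k-z_ke_3$ is a translate of $\mathcal C_a$.*

Every such limit is $1$-close to $\mathcal C_a$ in $\mathbb R^3$. For $z_k=0$, Lemma 4.2 shows that it is congruent to a tangent cone of $M$ at infinity. So it is a translate of $\mathcal C_a$, and $\tau^k(0,r)\to0$ for each $r$. For general $z_k$, Lemma 2.4(ii) then gives
$$\limsup_k\tau^k(z_k,r)\le Cr^{-1/2}.$$
If a limit were not a cross, Theorems 2.2 and 3.1 would make it a Scherk surface with vertical period. By periodicity, $\tau(0,r)$ for that surface stays above a positive constant as $r\to\infty$. This contradiction proves the claim.

Fix $j\in\{1,2\}$. Define the height over the $j$-th plane by
$$u^k(t,z)=u^k_j(t,z)\ \text{ for }t>0,\qquad u^k(t,z)=-u^k_{j+2}(-t,z)\ \text{ for }t<0 .$$
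Along a subsequence, $u^k(L_kt,L_kz)$ converges on $\{0<|t|<5,\ |z|<5\}$ to a harmonic function $v$ with $|v|\le1$.

**Claim 4.5.** *The function $v$ extends harmonically to the unit disk, and for every $t_0>K$,*
$$\limsup_k\ \sup_{t_0\le|t|\le L_k,\ |z|\le L_k}\big|u^k(t,z)-v(t/L_k,z/L_k)\big|\le Ct_0^{-2}. \tag{7}$$

Let $|z_k|\le 2L_k$ with $z_k/L_k\to z_*$. Consider a limit cross given by Claim 4.4, with $j$-th plane $\{X\cdot n_j=b\}$. For fixed $r$, we have $m_j^k(z_k,r)\to b+O(1/r)$. Apply Lemma 2.4(i) with $r'=\lambda L_k$, and let first $k$ and then $r$ tend to infinity. We obtain
$$b=(v*\eta_\lambda)(0,z_*)\qquad\text{for every }\lambda\in(0,1]. \tag{8}$$
So $b=b(z_*)$ depends only on $z_*$, and continuously. It follows that $u^k(\pm t_0,L_kz)\to b(z)$ uniformly for $|z|\le2$.

Given $\varepsilon>0$ and $|z_*|\le1$, consider on $\{t_0\le t\le L_k,\ |z|\le2L_k\}$ the barrier
$$\Gamma=\varepsilon+C(t_0^{-2}-t^{-2})+A\Big[\Big(\frac z{L_k}-z_*\Big)^2+\frac{2t}{L_k}-\frac{t^2}{L_k^2}\Big].$$
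By Lemma 2.3, $\Delta\Gamma\le-|\Delta u^k|$. For $A=A(\varepsilon)$ large and $k$ large, $|u^k-b(z_*)|\le\Gamma$ on the boundary, hence inside. The same holds for $t<0$. Taking $z_*=z/L_k$, we get
$$|u^k(t,z)-b(z/L_k)|\le\varepsilon+Ct_0^{-2}+2A|t|/L_k .$$
Therefore $v$ extends continuously by $v(0,z)=b(z)$, and (7) holds. By (8), $v$ has the mean value property at the points of $\{t=0\}$. So its difference from its harmonic replacement in a disk satisfies the maximum principle, and $v$ is harmonic. This proves the claim.

Let $l$ be the affine Taylor polynomial of $v$ at $0$. For an absolute constant $C_0\ge1$, we have $|\nabla l|\le C_0$, and $|v-l|\le C_0\vartheta^2$ on the disk of any radius $\vartheta\le1/2$. Replace the $j$-th plane by the graph of $l(\cdot/L_k)$ over it. Doing this for $j=1,2$ gives a cross $\mathcal C_k'$. Its normals have moved by at most $C_0/L_k$, and its axis is at bounded distance from the origin.

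For large $k$, $M_k$ is $2C_0\vartheta^2$-close to $\mathcal C'_k$ in $B_{\vartheta L_k}$. On the wings this follows from (7) with $t_0$ large. Within any fixed distance of the axis, it follows from Claim 4.4 and the identity $b(z)=v(0,z)$.

Choose $\vartheta=1/(1600C_0)$ and $\theta=\vartheta/400$, so that $2C_0\vartheta^2=\theta/2$. In the original coordinates, the ball $B_{\vartheta L_k}$ contains $B_{\theta R_k}$ for large $k$, by Lemma 4.2. The proposition follows with $C_1=200C_0$. ∎

*Proof of Theorem 4.1.* Let $\mathcal C$ be the given cross. There are $\varepsilon_k\to0$ such that $(\mathcal C,\varepsilon_kR_k,R_k)$ is admissible and $\varepsilon_kR_k\ge d_0$. For large $k$, apply Proposition 4.3 repeatedly. After $n$ steps,
$$d=(\theta/2)^n\varepsilon_kR_k,\qquad d/R=2^{-n}\varepsilon_k .$$
The normals move by at most $2C_1\varepsilon_k$ in total, so the angles remain in the interior of $I$. (In Proposition 4.3, the new angle is only asserted to lie in $I$ when this bound on the normals keeps it there.)

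Stop at the first $n$ with $d<d_0$. Then $d\ge\theta d_0/2$, so $R\ge\theta d_0/(2\varepsilon_k)$. We have obtained admissible triples $(\mathcal C_k,d_0,R_k')$ with $R_k'\to\infty$. By Lemma 4.2, a subsequence of $\mathcal C_k$ converges to a cross, and $M$ is $d_0$-close to it in all of $\mathbb R^3$. Theorem 3.1 completes the proof. ∎

**Corollary 4.6.** *Let $M$ be a connected, properly immersed minimal surface without boundary in $\mathbb R^3$, with*
$$\lim_{R\to\infty}R^{-2}\operatorname{Area}(M\cap B_R)<3\pi .$$
*Then $M$ is a plane, or $M$ is a singly periodic Scherk surface, or every tangent cone of $M$ at infinity is a double plane.*

*Proof.* By Lemma 2.1, each tangent cone at infinity is a plane, a cross or a double plane. In the first case $M$ is a plane by monotonicity. In the second, Theorem 4.1 applies. ∎
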